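# The Schrödinger–Poisson limit of the Einstein–Klein–Gordon equations, and long-time stability of dilute boson stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein–Klein–Gordon equations converge to the Schrödinger–Poisson system as the speed of light $c$ tends to infinity. The field may be real or complex. The data need no symmetry, may be arbitrarily large in Newtonian units, and may contain gravitational radiation. The solutions exist for Newtonian times $|t|\le c^\alpha$, where $\alpha>0$ is an absolute constant, and almost conserve the Newtonian mass and energy. For well-prepared data the mass density converges at rate $c^{-2}$. As a consequence, dilute boson stars and oscillatons are orbitally stable in full general relativity for $|t|\le c^\alpha$.

## 1. Introduction

Choose units in which $\hbar$, the particle mass and $4\pi G$ equal $1$. Put $\varepsilon=1/c$ and $x^0=ct$, so that $\partial_0=\varepsilon\partial_t$, and write $\partial=(\partial_0,\nabla)$. The Einstein–Klein–Gordon equations for a Lorentzian metric $g$ and a field $\phi:\mathbb R^{1+3}\to\mathbb R^n$ are

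$$
\mathrm{Ric}_{\mu\nu}=2\varepsilon^4\,\partial_\mu\phi\cdot\partial_\nu\phi+\varepsilon^2|\phi|^2g_{\mu\nu},\qquad \Box_g\phi=\varepsilon^{-2}\phi. \tag{EKG}
$$

The case $n=1$ is a real field and $n=2$ is a complex field. Let $\eta$ be the Minkowski metric and $I$ the $4\times4$ identity matrix. One expects that

$$
\phi\approx\sqrt2\,\mathrm{Re}\,(e^{-ic^2t}\psi),\qquad g\approx\eta-2\varepsilon^2U_\psi I,
$$

where the $\mathbb C^n$-valued function $\psi$ solves the Schrödinger–Poisson (or Schrödinger–Newton) system

$$
i\partial_t\psi=-\tfrac12\Delta\psi+U_\psi\psi,\qquad U_\psi:=\Delta^{-1}|\psi|^2. \tag{SP}
$$

This approximation goes back to Ruffini and Bonazzola [RB]. It is the standard model for dilute boson stars and for fuzzy dark matter. To our knowledge, it has not been justified for the Cauchy problem.

### Previous results

- **Formal derivations.** Giulini and Großardt [GG] derive (SP) by a formal expansion in spherical symmetry. Marangon, Ponno and Zanelli [MPZ] give a formal normal form for a semilinear model of (EKG), and leave the remainder estimates open.
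- **Scalar fields without Einstein's equations.** Masmoudi and Nakanishi [MN] and Bechouche, Mauser and Selberg [BMS] prove the limit for the Maxwell–Klein–Gordon system. Hassell, Jia, Sussman and Vasy [HJSV] prove it for the linear Klein–Gordon equation on prescribed curved backgrounds.
- **Einstein's equations with other matter.** Local-in-time Newtonian limits are due to Rendall [Re] for Vlasov matter and to Oliynyk [O1, O2] for fluids.
- **Stationary states.** Bizoń and Wasserman [BW] construct spherical boson stars. Stuart [St] proves the Newtonian limit for Einstein–Dirac bound states. Ground states of (SP) are orbitally stable [CL]. For relativistic boson stars and their real analogues, the oscillatons, the evidence for nonlinear stability is numerical; see for example [SS, Ma].
- **Small data.** LeFloch and Ma [LM] and Ionescu and Pausader [IP] prove global existence for (EKG) when the data are small in weighted norms. In the coordinates $X=cx$, where light speed is $1$, our field $\tilde\phi=\varepsilon^2\phi$ has width $\varepsilon^{-1}$, so $\||X|\tilde\phi\|_{L^2}\sim\varepsilon^{-1/2}$ is large.

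### Results

Write

$$
g=\eta+\varepsilon^2h,\qquad p=\varepsilon\partial_0\phi,\qquad z=\frac{\phi+ip}{\sqrt2},\qquad \Phi=(\phi,p,\varepsilon\nabla\phi).
$$

All norms are over $\mathbb R^3$, $H^\infty=\bigcap_kH^k$, and $\langle t\rangle=1+|t|$. We call data at $t=0$ *admissible of size $M$* if:

1. $h\in L^6$ and $\partial h,\Phi\in H^\infty$;
2. the Einstein constraint equations and the wave gauge condition $\partial_\mu(\sqrt{|g|}\,g^{\mu\nu})=0$ hold;
3. $\|\partial h\|_{H^3}+\|\Phi\|_{H^4}\le M$.

The system (SP) is globally well posed in $H^1$; see [GV], whose argument also applies to vector-valued $\psi$. It conserves the mass matrix and the energy,

$$
\mathcal G(\psi)=\int\psi\otimes\bar\psi\,dx,\qquad \mathcal H(\psi)=\tfrac12\|\nabla\psi\|_2^2-\tfrac12\|\nabla U_\psi\|_2^2 .
$$

**Theorem 1 (long-time existence).** There is an absolute constant $\alpha>0$ with the following property. For every $M$ and $n$ there are $\varepsilon_0,C>0$ such that, for $\varepsilon\le\varepsilon_0$, all admissible data of size $M$ launch a smooth solution of (EKG) in wave gauge on $|t|\le\varepsilon^{-\alpha}$. On this interval,

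$$
\|z\|_{H^1}\le C,\qquad \|\Phi\|_{H^4}\le C\langle t\rangle^3,\qquad \|\partial h\|_{H^3}\le C\langle t\rangle^7, \tag{1.1}
$$

$$
|\mathcal G(z(t))-\mathcal G(z(0))|+|\mathcal H(z(t))-\mathcal H(z(0))|\le C\varepsilon^{1/2}. \tag{1.2}
$$

Let $h^{\rm rad}$ solve $(\partial_0^2-\Delta)h^{\rm rad}=0$ with Cauchy data $(h+2U_zI,\ \partial_0h)|_{t=0}$. The number $r_0=\|\partial h^{\rm rad}\|_2$ measures the initial radiation. It is bounded in terms of $M$ but need not be small.

**Theorem 2 (the limit).** In the setting of Theorem 1, let $\psi$ solve (SP) with $\|\psi(0)\|_{H^1}\le M$. Put $d=\|z(0)-\psi(0)\|_2$ and $r=r_0+\varepsilon$. There is a real function $\chi(t,x)$ such that, for $|t|\le\varepsilon^{-\alpha}$ and with $C=C(M,n)$,

$$
\|e^{i(c^2t+\chi)}z-\psi\|_2\le Ce^{C|t|}(d+\varepsilon r),\qquad \|\chi\|_\infty\le C\langle t\rangle^C\varepsilon^{1/2}r, \tag{1.3}
$$

$$
\|\nabla(h+2U_\psi I-h^{\rm rad})\|_2+\|\partial_0(h-h^{\rm rad})\|_2\le Ce^{C|t|}(d+\varepsilon). \tag{1.4}
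$$

In particular,

$$
\big\||z|^2-|\psi|^2\big\|_1\le Ce^{C|t|}(d+\varepsilon r),\qquad
\big\|\phi-\sqrt2\,\mathrm{Re}(e^{-ic^2t}\psi)\big\|_2\le Ce^{C|t|}(d+\varepsilon^{1/2}r).
$$

With $\psi(0)=z(0)$, convergence therefore holds up to times equal to a small multiple of $\log c$. The next theorem shows that every $H^\infty$ solution of (SP) arises as such a limit.

**Theorem 3 (initial data).** Let $\psi_0\in H^\infty(\mathbb R^3;\mathbb C^n)$. Let $\Theta\in H^\infty$ be a symmetric, trace-free, divergence-free $2$-tensor on $\mathbb R^3$. For all small $\varepsilon$ there are admissible data, of size bounded independently of $\varepsilon$, with

$$
\|z(0)-\psi_0\|_{H^4}=O(\varepsilon^2),\qquad r_0=2\|\Theta\|_2+O(\varepsilon).
$$

For $\Theta=0$ and $\psi(0)=\psi_0$ we get $d+\varepsilon r=O(c^{-2})$.

Finally, let $Q_m$ be the positive radial minimizer of $\mathcal H$ among scalar functions with $\|\psi\|_2^2=m$ [Lb].

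**Theorem 4 (stability of stars).** Fix $m,M,\delta>0$ and a unit vector $\omega\in\mathbb C^n$. There are $\delta',\varepsilon_1>0$ such that the following holds for $\varepsilon\le\varepsilon_1$. If admissible data of size $M$ satisfy $\|z(0)-\omega Q_m\|_{H^1}\le\delta'$, then

$$
\sup_{|t|\le c^\alpha}\ \inf_{\theta\in\mathbb R,\ y\in\mathbb R^3}\|z(t)-e^{i\theta}\omega Q_m(\cdot-y)\|_{H^1}\le\delta .
$$

The case $n=1$ describes an oscillaton. The case $n=2$, $\omega=(1,\pm i)/\sqrt2$ describes a boson star. The time interval contains of order $c^{2+\alpha}$ oscillations of the field. We do not optimize $\alpha$, and we make no claim for infinite times.

### Method

We start from the idea of Faou and Schratz [FS] for the semilinear Klein–Gordon equation. One separates the fast phase $\theta=c^2t$ from the slow time, keeps the resonant harmonic in $\theta$, and removes every other harmonic by solving a homological equation. We build these correctors from the exact solution and use them inside quasilinear energy estimates. There are two obstacles.

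First, the pressure of the field is in general as large as its energy density, and oscillates like $e^{\pm2i\theta}$ (compare [KR]). A direct energy estimate controls the metric only for $|t|\lesssim1/c$. In Section 3 we remove these harmonics with a corrector and subtract the Newtonian potential.

Second, gravitational waves live on a third time scale, $ct$, and enter the matter equation at order one. Estimating their contribution directly gives bounds that grow at least exponentially. In Section 4 we remove it by a second corrector. This is a normal form in the sense of Shatah [Sh], arranged as a "good unknown" in the spirit of Alinhac [Al] so that no derivative is lost. The matter then obeys energy identities involving only the Newtonian potential, and these give polynomial bounds.

## 2. Preliminaries

### Calculus inequalities

Let $X^k=\{f\in L^6:\nabla f\in H^{k-1}\}$, with norm $\|\nabla f\|_{H^{k-1}}$. We use the following standard facts in $\mathbb R^3$.

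**(C1)** For $f\in X^2$, $\|f\|_\infty\lesssim\|\nabla f\|_2^{1/2}\|\Delta f\|_2^{1/2}$. The spaces $X^4$ and $H^k$ ($k\ge2$) are algebras. Also $X^4\cdot H^k\subset H^k$ for $0\le k\le4$, and $H^1\cdot H^1\subset L^2$.

**(C2)** If $|\beta|\ge1$, $k\geq 0$ and $k+|\beta|\le4$, then
$$\|[\partial^\beta,f]u\|_{H^k}\lesssim\|f\|_{X^4}\|u\|_{H^{k+|\beta|-1}}.$$
Multi-indices always denote spatial derivatives.

**(C3)** The maps $\Delta^{-1}:L^1\cap H^k\to X^{k+2}$, $\nabla\Delta^{-1}:H^k\to X^{k+1}$ and $\nabla\Delta^{-1}:L^{6/5}\to L^2$ are bounded.

**(C4)** By Hardy's inequality, $\|\Delta^{-1}(fu)\|_\infty\lesssim\|f\|_2\|\nabla u\|_2$ and $\|\nabla U_z\|_\infty\lesssim\|\nabla z\|_2^2$. In particular $\|\nabla U_z\|_2^2\lesssim\|z\|_2^3\|\nabla z\|_2$.

### The reduced equations

Define $V,B,A$ by

$$
N^2=-1/g^{00}=1+2\varepsilon^2V,\qquad N^2g^{0i}=\varepsilon^2B^i,\qquad a^{ij}=N^2g^{ij}=\delta^{ij}+\varepsilon^2A^{ij},
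$$

and put

$$
L=-N^2g^{\mu\nu}\partial_\mu\partial_\nu=\partial_0^2-2\varepsilon^2B^i\partial_i\partial_0-a^{ij}\partial_i\partial_j,\qquad \mathcal K=L+\varepsilon^{-2}N^2 .
$$

In wave gauge, (EKG) becomes

$$
\mathcal K\phi=0,\qquad Lh=N^2(S+\varepsilon^2\mathcal Q),\qquad S_{\mu\nu}=4\varepsilon^2\partial_\mu\phi\cdot\partial_\nu\phi+2|\phi|^2g_{\mu\nu}. \tag{2.1}
$$

Here $\mathcal Q$ is a quadratic form in $\partial h$ whose coefficients are universal analytic functions of $g$. Its precise form plays no role.

For fixed $\varepsilon$ we use the classical local theory [CB, HKM], applied to $(h-h|_{t=0},\phi)$. It gives a unique local solution of (2.1) with $\partial h,\Phi\in H^\infty$. The solution continues as long as $g$ stays in a fixed small neighborhood of $\eta$ and $\|\partial h\|_{H^3}+\|\Phi\|_{H^4}$ stays bounded. For admissible data the gauge condition propagates, so the solution solves (EKG). By time reversal it suffices to consider $t\ge0$.

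### Notation for errors

Consider a solution on $0\le t\le T$ and set

$$
\Lambda=\Lambda(T)=1+T+\sup_{[0,T]}\big(\|\partial h\|_{H^3}+\|\Phi\|_{H^4}\big).
$$

We assume that $\varepsilon$ is small and $\varepsilon\Lambda\le1$. Then $\|g-\eta\|_{X^4}\le\varepsilon$.

The notation $f=O_Y(\varepsilon^k)$ means

$$\sup_{[0,T]}\|f\|_Y\le C\varepsilon^k\Lambda^q,$$

where $q$ is an absolute constant and $C$ depends only on $n$. We omit $Y$ for scalars. Since $T\le\Lambda$, integration in $t$ preserves such bounds.

Each of $A,B,V$ has the form $\varepsilon^{-2}f(\varepsilon^2h)$ with $f$ analytic and $f(0)=0$. Hence $A,B,V=O_{X^4}(1)$ and $\partial_0(A,B,V)=O_{H^3}(1)$. Moreover,

$$
V=-\tfrac12h_{00}+O_{X^4}(\varepsilon^2),\quad \partial_0V=-\tfrac12\partial_0h_{00}+O_{H^3}(\varepsilon^2),\quad B^i=h_{0i}+O_{X^4}(\varepsilon^2). \tag{2.2}
$$

The Klein–Gordon equation reads

$$
\varepsilon\partial_0\phi=p,\qquad \varepsilon\partial_0p=-\phi+\varepsilon^2F,\qquad F=\Delta\phi-2V\phi+2\varepsilon B^i\partial_ip+\varepsilon^2A^{ij}\partial_i\partial_j\phi. \tag{2.3}
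$$

Recall that $\varepsilon\nabla\phi=O_{H^4}(1)$. It follows that

$$
F=O_{H^2}(1),\quad F-\Delta\phi=O_{H^3}(1),\quad \varepsilon\partial_0p=-\phi+O_{H^3}(\varepsilon),\quad \varepsilon\partial_0F=O_{H^2}(1). \tag{2.4}
$$

The last bound follows by differentiating $F$ and using the third.

## 3. The metric

Define

$$
\sigma=\tfrac12(|\phi|^2-|p|^2),\qquad \tau=\phi\cdot p,\qquad j_i=p\cdot\partial_i\phi,
$$

$$
\rho=|z|^2+\varepsilon^2\big(V|\phi|^2+\tfrac12|\nabla\phi|^2\big),\qquad U=\Delta^{-1}\rho .
$$

Since $\sigma+i\tau=\sum_az_a^2$, the functions $\sigma$ and $\tau$ carry the harmonics $e^{\pm2i\theta}$. From (2.3),

$$
\varepsilon\partial_0\tau=-2\sigma+\varepsilon^2\phi\cdot F,\qquad \varepsilon\partial_0|\phi|^2=2\tau,\qquad \partial_t|z|^2=p\cdot F. \tag{3.1}
$$

The first two identities solve the homological equations for $\sigma$ and $\tau$. The last two give

$$
\partial_t\rho=\operatorname{div}j+\varepsilon\,\partial_0V|\phi|^2+p\cdot(2\varepsilon B^i\partial_ip+\varepsilon^2A^{ij}\partial_i\partial_j\phi).
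$$

Therefore

$$
\partial_t\rho=\operatorname{div}j+O_{L^1\cap H^2}(\varepsilon),\qquad \rho=|z|^2+O_{L^1\cap H^3}(\varepsilon^2),\qquad U=U_z+O_{X^5}(\varepsilon^2). \tag{3.2}
$$

Let $D=\operatorname{diag}(-6,2,2,2)$. Let $J$ be the symmetric matrix with $J_{0i}=4j_i$ and $J_{00}=J_{ik}=0$. Using $|\phi|^2=|z|^2+\sigma$ and $|p|^2=|z|^2-\sigma$ in (2.1), we find

$$
Lh=2\rho I+\sigma D+\varepsilon J+O_{H^3}(\varepsilon^2). \tag{3.3}
$$

We remove the two leading terms by setting

$$
W=h+2UI,\qquad P=\partial_0h+\tfrac12\varepsilon\tau D .
$$

Then $W=O_{X^4}(1)$ and $P=O_{H^3}(1)$.

**Lemma 3.1.** With $f=2(\Delta^{-1}\operatorname{div}j)I-\frac12\tau D$,

$$
\begin{aligned}
\partial_0P-2\varepsilon^2B^i\partial_iP-a^{ij}\partial_i\partial_jW&=\varepsilon J+\tfrac12\varepsilon^2(\phi\cdot\Delta\phi)D+O_{H^3}(\varepsilon^2),\\
\partial_0W-P&=\varepsilon f+O_{X^4}(\varepsilon^2).
\end{aligned} \tag{3.4}
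$$

Consequently,

$$
\|\partial h(t)\|_{H^3}\lesssim\|\partial h(0)\|_{H^3}+\langle t\rangle\sup_{[0,t]}\|\Phi\|_{H^4}^2+O(\varepsilon). \tag{3.5}
$$

*Proof.* By (3.1), the left side of the first equation equals

$$
Lh-\sigma D+\tfrac12\varepsilon^2(\phi\cdot F)D-\varepsilon^3(B^i\partial_i\tau)D-2\rho I-2\varepsilon^2(A^{ij}\partial_i\partial_jU)I .
$$

Now use (3.3) and (2.4). The second equation follows from $\partial_0W-P=2\varepsilon\,\partial_tU\,I-\frac12\varepsilon\tau D$ and (3.2).

For (3.5), define

$$
\mathcal W^2=\sum_{|\beta|\le3}\int|\partial^\beta P|^2+a^{ij}\,\partial_i\partial^\beta W\cdot\partial_j\partial^\beta W .
$$

Apply $\partial^\beta$ to (3.4). By (C2), the commutators are $O_{L^2}(\varepsilon^2)$. In $\partial_0\mathcal W^2$ the principal terms cancel after integration by parts. This leaves terms with a derivative on $a$ or $\varepsilon^2B$, and these derivatives are $O_{L^\infty}(\varepsilon^2)$. The sources satisfy

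$$
\|J\|_{H^3}+\|\varepsilon\phi\cdot\Delta\phi\|_{H^3}+\|f\|_{X^4}\lesssim\|\Phi\|_{H^4}^2 .
$$

Since $\partial_t=\varepsilon^{-1}\partial_0$, we obtain

$$\frac d{dt}\mathcal W^2\lesssim\big(\|\Phi\|_{H^4}^2+O(\varepsilon)\big)\mathcal W.$$

Finally, $\mathcal W\simeq\|(P,\nabla W)\|_{H^3}$ and $\|(P,\nabla W)-\partial h\|_{H^3}\lesssim\|\Phi\|_{H^4}^2+O(\varepsilon)$. This gives (3.5). ∎

At leading order the matter feels only the $00$ component. Put

$$
w=-\tfrac12W_{00},\qquad v=-\tfrac12P_{00}=-\tfrac12\partial_0h_{00}+\tfrac32\varepsilon\tau .
$$

**Lemma 3.2.** We have

$$
V=U_z+w+O_{X^4}(\varepsilon^2),\qquad v=O_{H^3}(1),\qquad \partial_0v=\Delta w+O_{H^2}(\varepsilon^2), \tag{3.6}
$$

$$
Lv=O_{H^2}(\varepsilon),\qquad \partial^2v=O_{H^1}(1). \tag{3.7}
$$

*Proof.* The bounds (3.6) follow from (2.2), (3.2) and (3.4), because $J_{00}=0$.

For (3.7), use the exact equation

$$
Lh_{00}=2|z|^2-6\sigma+\varepsilon^2\mathcal R,\qquad \mathcal R=2|\phi|^2h_{00}+2VS_{00}+N^2\mathcal Q_{00}.
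$$

Equation (3.3) gives $\partial_0^2h=O_{H^2}(1)$. Together with (2.4), this gives $\varepsilon\partial_0\mathcal R=O_{H^2}(1)$. Also $\partial_0|z|^2=O_{H^2}(\varepsilon)$ by (3.1). The commutator

$$
[L,\partial_0]=2\varepsilon^2(\partial_0B^i)\partial_i\partial_0+\varepsilon^2(\partial_0A^{ij})\partial_i\partial_j \tag{3.8}
$$

sends $h$ to $O_{H^2}(\varepsilon^2)$. Hence

$$L\partial_0h_{00}=-6\partial_0\sigma+O_{H^2}(\varepsilon).$$

On the other hand, (3.1) and (2.4) give

$$
L(\varepsilon\tau)=\varepsilon\partial_0^2\tau+O_{H^2}(\varepsilon)=-2\partial_0\sigma+O_{H^2}(\varepsilon).
$$

The two singular terms $\partial_0\sigma$ cancel in $Lv$, which proves the first bound in (3.7). By (3.6), $\nabla\partial v=O_{H^1}(1)$. The bound on $Lv$ then controls $\partial_0^2v$. ∎

## 4. The matter field

The main estimate says that the radiative part $w$ of the potential drops out of the energy identities, including the one at top order.

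**Proposition 4.1.** For $|\beta|\le4$,

$$
\tfrac12\|\partial^\beta\Phi(t)\|_2^2=\tfrac12\|\partial^\beta\Phi(0)\|_2^2-2\int_0^t\!\!\int[\partial^\beta,U_z]\phi\cdot\partial^\beta p\,dx\,dt'+O(\varepsilon). \tag{4.1}
$$

*Proof.* For $1\le|\gamma|\le4$ put $\zeta_\gamma=\partial^\gamma\Delta^{-1}v$. The good unknown is

$$
y_\beta=\partial^\beta\phi-\varepsilon\sum_{0\ne\gamma\le\beta}\binom\beta\gamma\,\zeta_\gamma\,\partial^{\beta-\gamma}p .
$$

Fix one term of the sum. Write $l=|\gamma|$, $\kappa=\beta-\gamma$, $\zeta=\zeta_\gamma$ and $u=\partial^\kappa p$, so that $|\kappa|\le4-l$. Set

$$
Y_1=L^\infty,\qquad Y_2=H^1,\qquad Y_3=Y_4=L^2 .
$$

In all four cases $Y_l\cdot H^{l-1}\subset L^2$.

*Step 1. The gravitational factor satisfies*

$$
\zeta,\ \partial\zeta,\ L\zeta=O_{Y_l}(1),\qquad \partial_0\zeta=\partial^\gamma w+O_{Y_l}(\varepsilon^2). \tag{4.2}
$$

The operator $\partial^\gamma\Delta^{-1}$ maps $H^2$ to $Y_l$ for every $l$, and maps $H^1$ to $Y_l$ for $l\le3$. So Lemma 3.2 gives everything except the bound on $L\zeta$ when $l=4$.

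In that case write $\zeta=\mathsf Rv'$, where $\mathsf R=\partial_i\partial_k\Delta^{-1}$ and $v'$ is a second spatial derivative of $v$. By Lemma 3.2 and (C2), both $\partial v'$ and $Lv'$ are $O_{L^2}(1)$.

The symbol of $\mathsf R$ is smooth away from $0$ and homogeneous of degree zero, so $|\mathsf R(\xi)-\mathsf R(\xi')|\,|\xi'|\lesssim|\xi-\xi'|$. Young's inequality gives an elementary form of Calderón's commutator estimate:

$$
\|[\mathsf R,b]\nabla f\|_2\lesssim\big\||\xi|\,\hat b\big\|_{L^1}\|f\|_2\lesssim\|b\|_{X^4}\|f\|_2 .
$$

Apply it with $b$ a component of $A$ or $B$, and $f$ a component of $\partial v'$. This gives $[L,\mathsf R]v'=O_{L^2}(\varepsilon^2)$. Hence $L\zeta=\mathsf RLv'+[L,\mathsf R]v'=O_{L^2}(1)$.

*Step 2. The matter factor satisfies*

$$
u,\ \nabla u,\ \mathcal Ku=O_{H^{l-1}}(1),\qquad \varepsilon\partial_0u=-\partial^\kappa\phi+O_{H^{l-1}}(\varepsilon). \tag{4.3}
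$$

Since $|\kappa|+l-1\le3$, all the bounds except the one on $\mathcal Ku$ follow from $p=O_{H^4}(1)$ and (2.4). By $\mathcal K\phi=0$ and (3.8),

$$
\mathcal Kp=2\varepsilon^2(\partial_0B^i)\partial_ip+\varepsilon^3(\partial_0A^{ij})\partial_i\partial_j\phi-2\varepsilon(\partial_0V)\phi=O_{H^3}(\varepsilon).
$$

For any multi-index $\kappa$ and any function $y$,

$$
[\mathcal K,\partial^\kappa]y=2\varepsilon[\partial^\kappa,B^i]\partial_i(\varepsilon\partial_0y)+\varepsilon[\partial^\kappa,A^{ij}]\partial_i(\varepsilon\partial_jy)-2[\partial^\kappa,V]y. \tag{4.4}
$$

Take $y=p$. We have $\varepsilon\partial p=O_{H^3}(1)$, so (C2) shows that (4.4) is $O_{H^{l-1}}(1)$. This proves (4.3).

*Step 3. The cancellation.* The product rule gives

$$
\begin{aligned}
\mathcal K(\varepsilon\zeta u)={}&2\,\partial_0\zeta\;\varepsilon\partial_0u+\varepsilon(L\zeta)u+\varepsilon\zeta\,\mathcal Ku\\
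&-2\varepsilon^3B^i(\partial_i\zeta\,\partial_0u+\partial_0\zeta\,\partial_iu)-2\varepsilon a^{ij}\partial_i\zeta\,\partial_ju .
\end{aligned}
$$

By (4.2) and (4.3), the first term is $-2\,\partial^\gamma w\,\partial^\kappa\phi+O_{L^2}(\varepsilon)$, and all the others are $O_{L^2}(\varepsilon)$. Summing over $\gamma$ with the binomial weights yields $-2[\partial^\beta,w]\phi+O_{L^2}(\varepsilon)$.

On the other hand, (4.4) and (C2) give $\mathcal K\partial^\beta\phi=-2[\partial^\beta,V]\phi+O_{L^2}(\varepsilon)$. Subtracting and using (3.6), we obtain

$$
\mathcal Ky_\beta=-2[\partial^\beta,U_z]\phi+O_{L^2}(\varepsilon). \tag{4.5}
$$

The bounds (4.2) and (4.3) also give

$$
(y_\beta,\ \varepsilon\partial_0y_\beta,\ \varepsilon\nabla y_\beta)=\partial^\beta\Phi+O_{L^2}(\varepsilon). \tag{4.6}
$$

*Step 4. The energy identity.* Define

$$
E[y]=\tfrac12\int N^2|y|^2+|\varepsilon\partial_0y|^2+\varepsilon^2a^{ij}\partial_iy\cdot\partial_jy .
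$$

Integration by parts gives

$$
\begin{aligned}
\frac d{dt}E[y]=\int\varepsilon\partial_0y\cdot\mathcal Ky+\varepsilon\int\Big(&\partial_0V|y|^2-\operatorname{div}B\,|\varepsilon\partial_0y|^2\\
&-\partial_iA^{ij}\,\varepsilon\partial_0y\cdot\varepsilon\partial_jy+\tfrac12\partial_0A^{ij}\,\varepsilon\partial_iy\cdot\varepsilon\partial_jy\Big).
\end{aligned} \tag{4.7}
$$

Take $y=y_\beta$. By (4.6), the second term on the right is $O(\varepsilon)$, and $E[y_\beta]=\frac12\|\partial^\beta\Phi\|_2^2+O(\varepsilon)$. Insert (4.5) and (4.6) into the first term and integrate in time. ∎

**Corollary 4.2.** We have $\mathcal G(z(t))=\mathcal G(z(0))+O(\varepsilon)$ and $\mathcal H(z(t))=\mathcal H(z(0))+O(\varepsilon)$.

*Proof.* For a unit vector $e\in\mathbb R^n$, we have $\mathcal K(e\cdot\phi)=0$ and $E[e\cdot\phi]=\|e\cdot z\|_2^2+O(\varepsilon^2)$. So (4.7) and polarization give the claim for $\mathrm{Re}\,\mathcal G$. For the imaginary part, (2.3) and the symmetry of $\Delta-2V$ give

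$$
\frac d{dt}\int(p_a\phi_b-\phi_ap_b)=\int(F_a\phi_b-\phi_aF_b)=O(\varepsilon).
$$

For the energy, sum (4.1) over $|\beta|=1$, replace $U_z$ by $U$, and use $\phi\cdot\partial_ip=\partial_i\tau-j_i$. After integrating by parts in space,

$$
\|\nabla z\|_2^2\,\Big|_0^t=\int_0^t\!\!\int\big(2\rho\tau-2U\operatorname{div}j\big)+O(\varepsilon).
$$

We have $2\tau=\varepsilon^2\partial_t|\phi|^2$ and $\partial_t\rho=O_{L^2}(1)$. An integration by parts in time therefore shows that the first term contributes $O(\varepsilon^2)$. For the second term, (3.2) gives

$$
-2\int U\operatorname{div}j=-2\int U\partial_t\rho+O(\varepsilon)=\frac d{dt}\|\nabla U\|_2^2+O(\varepsilon).
$$

Since $\nabla U=\nabla U_z+O_{L^2}(\varepsilon^2)$, the claim follows. ∎

## 5. Proof of Theorem 1

We first note that for $2\le k\le4$ and $|\beta|\le k$,

$$
\|[\partial^\beta,U_z]\phi\|_2\lesssim\|z\|_{H^1}^2\|z\|_{H^{k-1}}. \tag{5.1}
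$$

Terms with exactly one derivative on $U_z$ are covered by (C4). For $|\gamma|\ge2$, use the $L^3$ boundedness of $\nabla^2\Delta^{-1}$ and the embedding $H^1\subset L^6$. They bound $\|\partial^\gamma U_z\|_3\|\partial^{\beta-\gamma}\phi\|_6$ by a sum of products

$$\|z\|_{H^{k_1}}\|z\|_{H^{k_2}}\|z\|_{H^{k_3}},\qquad k_i\ge1,\quad \sum_i(k_i-1)\le k-2.$$

Interpolation between $H^1$ and $H^{k-1}$ gives (5.1).

Choose an absolute constant $q\ge1$ such that the errors in (3.5), (4.1) and Corollary 4.2 are at most $C(n)\varepsilon\Lambda^q$. Suppose that

$$
\varepsilon\Lambda(T)^q\le1. \tag{5.2}
$$

From now on constants may depend on $M$ and $n$, but not on $\varepsilon$ or $T$.

By Corollary 4.2, $\|z\|_2$ and $\mathcal H(z)$ are bounded on $[0,T]$. By (C4), so is $\|z\|_{H^1}$.

Put $m_k(t)=1+\sup_{[0,t]}\|\Phi\|_{H^k}$. Since $\|\varepsilon\nabla\phi\|_{H^1}\lesssim\varepsilon\Lambda\le1$, we have $m_1\le C$. For $k=2,3,4$, the estimates (4.1) and (5.1) give

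$$m_k^2\le C+Ct\,m_{k-1}m_k,\qquad\text{hence}\qquad m_k\le C\langle t\rangle m_{k-1}.$$

Thus $m_4\le C\langle t\rangle^3$. Then (3.5) gives $\|\partial h\|_{H^3}\le C\langle t\rangle^7$.

We have shown that (5.2) implies (1.1) on $[0,T]$, and hence $\Lambda(T)\le C\langle T\rangle^7$. Set $\alpha=1/(14q)$. For $T\le\varepsilon^{-\alpha}$ and $\varepsilon$ small, (5.2) therefore improves to

$$
\varepsilon\Lambda(T)^q\le C\varepsilon^{1/2}\le\tfrac12 .
$$

Condition (5.2) holds strictly at $T=0$ when $\varepsilon$ is small. Continuity and the continuation criterion now give existence, and (5.2), up to $T=\varepsilon^{-\alpha}$. The last display and Corollary 4.2 give (1.2). ∎

## 6. Proof of Theorem 2

By Theorem 1, $O_Y(\cdot)$ now denotes a bound that holds up to a factor $C\langle T\rangle^C$. Note that $\varepsilon\le r\le C$.

**Step 1. The radiation field.** From (3.4),

$$
\partial_0P-\Delta W=\varepsilon J+O_{L^2}(\varepsilon^2),\qquad \partial_0W-P=\varepsilon f+O_{X^1}(\varepsilon^2). \tag{6.1}
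$$

We split the sources into slow and oscillating parts. Write

$$j=j^\flat+\tfrac12\nabla\tau,\qquad j^\flat_i=\tfrac12(p\cdot\partial_i\phi-\phi\cdot\partial_ip).$$

The part $j^\flat$ is slow: by (2.3),

$$
\partial_tj_i^\flat=\tfrac12(F\cdot\partial_i\phi-\phi\cdot\partial_iF)=O_{L^1\cap L^2}(1).
$$

Using $2\tau=\varepsilon\partial_0|\phi|^2$, we get $J=J^\flat+\varepsilon\partial_0J^\sharp$ and $f=f^\flat+\varepsilon\partial_0f^\sharp$, where

$$
J^\flat_{0i}=4j^\flat_i,\qquad J^\sharp_{0i}=\partial_i|\phi|^2,\qquad f^\flat=2(\Delta^{-1}\operatorname{div}j^\flat)I,\qquad f^\sharp=\tfrac12|\phi|^2(I-\tfrac12D).
$$

The matrices $J^\flat$ and $J^\sharp$ are symmetric, and their other entries vanish. Define

$$
\tilde P=P+\varepsilon f^\flat-\varepsilon^2J^\sharp,\qquad \tilde W=W+\varepsilon\Delta^{-1}J^\flat-\varepsilon^2f^\sharp .
$$

By (6.1) and (C3),

$$
\begin{aligned}
\partial_0\tilde P-\Delta\tilde W&=\varepsilon^2(\partial_tf^\flat+\Delta f^\sharp)+O_{L^2}(\varepsilon^2)=O_{L^2}(\varepsilon^2),\\
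\partial_0\tilde W-\tilde P&=\varepsilon^2(\Delta^{-1}\partial_tJ^\flat+J^\sharp)+O_{X^1}(\varepsilon^2)=O_{X^1}(\varepsilon^2).
\end{aligned}
$$

At $t=0$, the difference $(\tilde P,\nabla\tilde W)-\partial h^{\rm rad}$ is $O_{L^2}(\varepsilon)$. Apply the flat energy estimate on $0\le x^0\le T/\varepsilon$. Since the correctors are themselves $O(\varepsilon)$ in the energy norm, we obtain

$$
(P,\nabla W)=\partial h^{\rm rad}+O_{L^2}(\varepsilon). \tag{6.2}
$$

With (2.2) and $W_{0i}=h_{0i}$, this implies

$$
v,\ \nabla w,\ \partial_0V,\ \nabla B=O_{L^2}(r). \tag{6.3}
$$

**Step 2. The phase.** Define

$$\chi(t,x)=\int_0^tw(t',x)\,dt'.$$

Then $\nabla\chi=O_{L^2}(r)$. By (3.6),

$$
\Delta\chi=\varepsilon\big(v(t)-v(0)\big)+O_{L^2}(\varepsilon^2)=O_{L^2}(\varepsilon r),\qquad\text{hence}\qquad \nabla\chi=O_{L^6}(\varepsilon r). \tag{6.4}
$$

Now (C1) gives the bound on $\|\chi\|_\infty$ in (1.3).

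**Step 3. The Schrödinger equation.** Put $\mathsf H=-\frac12\Delta+V$. By (2.3), and because $\|B\|_6\|\nabla p\|_3=O(r)$,

$$
i\partial_tz=\varepsilon^{-2}z-F/\sqrt2=\varepsilon^{-2}z+\mathsf H(z+\bar z)+O_{L^2}(\varepsilon r).
$$

The term $\mathsf H\bar z$ is a nonresonant harmonic. Solving its homological equation leads to

$$
\tilde z=z+\tfrac12\varepsilon^2\mathsf H\bar z=z+O_{H^2}(\varepsilon^2).
$$

We have $i\partial_t\bar z=-\varepsilon^{-2}\bar z+O_{H^2}(1)$. By (6.3), we also have $\varepsilon^2\partial_tV=\varepsilon\partial_0V=O_{L^2}(\varepsilon r)$. Therefore

$$
i\partial_t\tilde z=\varepsilon^{-2}z+\mathsf Hz+\tfrac12\mathsf H\bar z+O_{L^2}(\varepsilon r)=(\varepsilon^{-2}+\mathsf H)\tilde z+O_{L^2}(\varepsilon r).
$$

Set $\Psi=e^{i(c^2t+\chi)}\tilde z$. By (3.6), differentiating the phase in $t$ removes $\varepsilon^{-2}+w$ from the potential. By (6.4), commuting the phase with $\Delta$ costs at most

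$$
2\|\nabla\chi\|_6\|\nabla\tilde z\|_3+\|\Delta\chi\|_2\|\tilde z\|_\infty+\|\nabla\chi\|_6^2\|\tilde z\|_6=O(\varepsilon r).
$$

We conclude that

$$
i\partial_t\Psi=(-\tfrac12\Delta+U_z)\Psi+O_{L^2}(\varepsilon r).
$$

**Step 4. Comparison with (SP).** Let $e(t)=\|\Psi-\psi\|_2$. Then $e(0)\le d+C\varepsilon^2$ and $\||z|-|\psi|\|_2\le e+O(\varepsilon^2)$. Both $z$ and $\psi$ are bounded in $H^1$ uniformly in time. So (C3) and (C4) give

$$
\|U_z-U_\psi\|_\infty+\|\nabla(U_z-U_\psi)\|_2\le Ce+O(\varepsilon^2), \tag{6.5}
$$

with $C$ independent of $T$. Since $-\frac12\Delta+U_z$ is symmetric,

$$
e(t)\le e(0)+\int_0^t\|(U_z-U_\psi)\psi\|_2\,dt'+O(\varepsilon r)\le d+C\int_0^te\,dt'+O(\varepsilon r).
$$

Gronwall's inequality gives the first bound in (1.3). Combining it with (6.2) and (6.5) gives (1.4). The last two assertions of the theorem follow from (1.3) and $\phi=\sqrt2\,\mathrm{Re}\,z$. ∎

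## 7. Proof of Theorem 3

We use the conformal method of Lichnerowicz and York [CB]. Let $\bar g$ be the induced metric on $\{t=0\}$, $\mathbf n$ the future unit normal, and $K=\frac12\mathcal L_{\mathbf n}\bar g$. When $\operatorname{tr}K=0$, the constraints are

$$
\bar\nabla^kK_{ik}=2\varepsilon^4\,\mathbf n\phi\cdot\partial_i\phi,\qquad
\mathrm{Scal}(\bar g)-|K|_{\bar g}^2=2\varepsilon^4\big(|\mathbf n\phi|^2+|\nabla\phi|_{\bar g}^2+\varepsilon^{-2}|\phi|^2\big).
$$

Write $\psi_0=(\phi_0+ip_0)/\sqrt2$ with $\phi_0,p_0$ real. Solve

$$\Delta Y+\tfrac13\nabla\operatorname{div}Y=2p_0\cdot\nabla\phi_0$$

by the Fourier transform. The right side lies in $L^1\cap H^\infty$, so $\nabla Y\in H^\infty$. The tensor

$$
\Sigma_{ik}=\Theta_{ik}+\varepsilon\big(\partial_iY_k+\partial_kY_i-\tfrac23\delta_{ik}\operatorname{div}Y\big)
$$

is trace-free and satisfies $\partial_k\Sigma_{ik}=2\varepsilon\,p_0\cdot\partial_i\phi_0$. With $\Omega=1+\varepsilon^2u$, set

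$$
\bar g=\Omega^4\delta,\qquad K=\varepsilon^2\Omega^{-2}\Sigma,\qquad \phi=\phi_0,\qquad \mathbf n\phi=\varepsilon^{-1}\Omega^{-6}p_0 .
$$

The first constraint holds because $\bar\nabla^kK_{ik}=\varepsilon^2\Omega^{-6}\partial_k\Sigma_{ik}$. Since $\mathrm{Scal}(\bar g)=-8\Omega^{-5}\Delta\Omega$, the second becomes

$$
-8\Delta u=\Omega^{-7}\big(2|p_0|^2+\varepsilon^2|\Sigma|^2\big)+2\varepsilon^2\Omega|\nabla\phi_0|^2+2\Omega^5|\phi_0|^2 .
$$

The right side equals $4|\psi_0|^2+\varepsilon^2\mathcal N_\varepsilon(u)$. On each ball of $X^4$, the map $\mathcal N_\varepsilon$ is bounded and Lipschitz into $L^1\cap H^2$, uniformly for small $\varepsilon$. By (C3) and the contraction principle, there is a solution with

$$\|u+\tfrac12U_{\psi_0}\|_{X^4}=O(\varepsilon^2).$$

Iterating (C3) in the equation gives $\nabla u\in H^\infty$.

Complete the data by

$$
g_{00}=-\Omega^{-4},\quad g_{0i}=0,\quad \partial_0g_{0\mu}=0,\quad \partial_0g_{ik}=2\Omega^{-2}K_{ik},\quad \partial_0\phi=\Omega^{-2}\mathbf n\phi .
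$$

At $t=0$ we then have $\sqrt{|g|}\,g^{ik}=\delta^{ik}$, $g^{0i}=0$ and $\partial_0g^{0\mu}=0$. Also $\partial_0\sqrt{|g|}=0$, because $K$ is trace-free. So the wave gauge condition holds.

Finally,

$$
\|h+2U_{\psi_0}I\|_{X^4}=O(\varepsilon^2),\qquad \|\partial_0h_{ik}-2\Theta_{ik}\|_{H^3}=O(\varepsilon),\qquad p=\Omega^{-8}p_0 .
$$

These give the bound on the size and the two stated estimates. ∎

## 8. Proof of Theorem 4

We use two known facts about scalar functions with $\|\psi\|_2^2=m$.

- The minimizers of $\mathcal H$ are exactly the translates and phase rotations of one smooth positive function $Q_m$ (Lieb [Lb]).
- Every minimizing sequence is precompact in $H^1$ up to translations (Lions [Ls]; see also [CL]).

We follow the argument of Cazenave and Lions. Suppose the theorem fails. Then there are $\varepsilon_k\to0$, solutions with $z_k(0)\to\omega Q_m$ in $H^1$, and times $|t_k|\le\varepsilon_k^{-\alpha}$, such that $u_k=z_k(t_k)$ has distance greater than $\delta$ from the orbit of $\omega Q_m$. By Theorem 1, $u_k$ is bounded in $H^1$ and

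$$
\mathcal H(u_k)\to\mathcal H(Q_m),\qquad \mathcal G(u_k)\to m\,\omega\otimes\bar\omega .
$$

We have $\mathcal H(|u_k|)\le\mathcal H(u_k)$ and $\|u_k\|_2^2\to m$. So $|u_k|$, normalized to have mass $m$, is a scalar minimizing sequence. After translating and passing to a subsequence, $|u_k|\to Q_m$ in $H^1$.

In particular $|u_k|^2$ is tight. By Rellich's theorem, a further subsequence of $u_k$ converges strongly in $L^2$ and weakly in $H^1$ to some $u$ with $|u|=Q_m$. The potential energy depends only on $|u_k|$, so $\|\nabla u_k\|_2\to\|\nabla Q_m\|_2$.

Write $u=Q_m\omega'$ with $\omega'\in H^1_{\rm loc}$ and $|\omega'|=1$. Then

$$
\|\nabla Q_m\|_2^2\ge\|\nabla u\|_2^2=\|\nabla Q_m\|_2^2+\|Q_m\nabla\omega'\|_2^2 .
$$

Hence $\omega'$ is constant and $u_k\to\omega'Q_m$ strongly in $H^1$. The limit of $\mathcal G(u_k)$ gives $\omega'\otimes\bar\omega'=\omega\otimes\bar\omega$, so $\omega'=e^{i\theta}\omega$ for some $\theta$. This contradicts the choice of $u_k$. ∎

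## References

[Al] S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels, *Comm. PDE* 14 (1989).

[BMS] P. Bechouche, N. Mauser, S. Selberg, Nonrelativistic limit of Klein–Gordon–Maxwell to Schrödinger–Poisson, *Amer. J. Math.* 126 (2004).

[BW] P. Bizoń, A. Wasserman, On existence of mini-boson stars, *Comm. Math. Phys.* 215 (2000).

[CB] Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford University Press, 2009.

[CL] T. Cazenave, P.-L. Lions, Orbital stability of standing waves for some nonlinear Schrödinger equations, *Comm. Math. Phys.* 85 (1982).

[FS] E. Faou, K. Schratz, Asymptotic preserving schemes for the Klein–Gordon equation in the non-relativistic limit regime, *Numer. Math.* 126 (2014); arXiv:1212.1333.

[GG] D. Giulini, A. Großardt, The Schrödinger–Newton equation as a non-relativistic limit of self-gravitating Klein–Gordon and Dirac fields, *Class. Quantum Grav.* 29 (2012).

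[GV] J. Ginibre, G. Velo, On a class of non linear Schrödinger equations with non local interaction, *Math. Z.* 170 (1980).

[HJSV] A. Hassell, Q. Jia, E. Sussman, A. Vasy, Microlocal analysis of the non-relativistic limit of the Klein–Gordon equation: Asymptotics, arXiv:2511.08724.

[HKM] T. Hughes, T. Kato, J. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, *Arch. Rational Mech. Anal.* 63 (1977).

[IP] A. Ionescu, B. Pausader, *The Einstein–Klein–Gordon Coupled System: Global Stability of the Minkowski Solution*, Princeton University Press, 2022.

[KR] A. Khmelnitsky, V. Rubakov, Pulsar timing signal from ultralight scalar dark matter, *JCAP* 02 (2014) 019.

[Lb] E. Lieb, Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation, *Stud. Appl. Math.* 57 (1977).

[LM] P. LeFloch, Y. Ma, *The Global Nonlinear Stability of Minkowski Space for Self-Gravitating Massive Fields*, World Scientific, 2017.

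[Ls] P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 1 (1984).

[Ma] G. A. Marks, Stability and formation of solitonic boson stars, arXiv:2609.30021.

[MN] N. Masmoudi, K. Nakanishi, Nonrelativistic limit from Maxwell–Klein–Gordon and Maxwell–Dirac to Poisson–Schrödinger, *Int. Math. Res. Not.* (2003).

[MPZ] G. Marangon, A. Ponno, L. Zanelli, From Klein–Gordon–Wave to Schrödinger–Wave: a normal form approach, arXiv:2504.20576.

[O1] T. Oliynyk, The Newtonian limit for perfect fluids, *Comm. Math. Phys.* 276 (2007).

[O2] T. Oliynyk, The fast Newtonian limit for perfect fluids, arXiv:0908.4455.

[RB] R. Ruffini, S. Bonazzola, Systems of self-gravitating particles in general relativity and the concept of an equation of state, *Phys. Rev.* 187 (1969).

[Re] A. Rendall, The Newtonian limit for asymptotically flat solutions of the Vlasov–Einstein system, *Comm. Math. Phys.* 163 (1994).

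[Sh] J. Shatah, Normal forms and quadratic nonlinear Klein–Gordon equations, *Comm. Pure Appl. Math.* 38 (1985).

[SS] E. Seidel, W.-M. Suen, Oscillating soliton stars, *Phys. Rev. Lett.* 66 (1991).

[St] D. Stuart, Existence and Newtonian limit of nonlinear bound states in the Einstein–Dirac system, arXiv:0906.4661.
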